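\documentclass[pra,aps,preprint,amsmath,amssymb]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hrel}{\mathcal{H}}
\begin{document}

\title{The Size of the Overhauser Instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the electron gas in two and three dimensions in the Hartree--Fock approximation. Overhauser showed that its Fermi sea is unstable at every density. At high density the energy gain and the transition temperature are known to be exponentially small, but the exponents in the existing bounds do not match. We determine both quantities up to constant factors. Let $k_F$ be the Fermi momentum in atomic units and $\Theta=\exp(-\pi^{3/2}k_F^{1/2})$. We prove that the gain per electron is of order $k_F^2\Theta^2$ and that the transition temperature is of order $k_F^2\Theta$. We also find the order of the best gain that a given number of density waves can produce. It follows that a nearly optimal state must contain exponentially many waves.
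\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Electrons moving in a uniform positive background are the basic model of a metal. In the Hartree--Fock approximation the filled Fermi sea is a stationary state, and one might expect it to be the ground state at high density, where the Coulomb forces are weak. Overhauser \cite{ov1,ov2} discovered that it never is. Mixing plane waves at opposite points of the Fermi sphere creates a spin density wave, which lowers the energy however weak the coupling. Numerical minimization confirms that translation invariance is broken \cite{zc,bdbh}, but at high density the effect is too small to be computed in this way.

Let $k_F$ be the Fermi momentum in atomic units. In three dimensions $k_F=(9\pi/4)^{1/3}/r_s$, where $r_s$ is the Wigner--Seitz radius. Delyon, Bernu, Baguet and Holzmann \cite{dbbh} optimized the shape of Overhauser's wave and obtained an energy gain with the exponential factor $\exp(-23.14/\sqrt{r_s})$. In the opposite direction, Gontier, Hainzl and Lewin \cite{ghl} proved that the gain of any state is exponentially small in $1/\sqrt{r_s}$, and that the instability occurs only at exponentially small temperatures. Their bound on the gain has a smaller constant in the exponent. To our knowledge the true exponents have remained open, as has the question whether a few density waves come close to the minimum.

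We answer these questions in dimensions $d=2,3$. Let $\Delta e$ be the largest energy gain per electron and $T_c$ the transition temperature. We prove that for large $k_F$
\begin{equation}\label{1}
\Delta e\asymp k_F^2\,\Theta^2,\qquad T_c\asymp k_F^2\,\Theta,\qquad \Theta:=\exp\bigl(-\pi^{3/2}k_F^{1/2}\bigr).
\end{equation}
Here $\asymp$ means that the ratio of the two sides stays between positive constants. For $d=3$ we have $\Theta^2=\exp(-b_0/\sqrt{r_s})$ with $b_0=2\pi^{3/2}(9\pi/4)^{1/6}\approx15.43$, whereas the factor in \cite{dbbh} is $\Theta^3$. We show that the exponent of \cite{dbbh} is optimal for any fixed number of waves. The true gain is exponentially larger, and is reached by covering the Fermi surface with waves.

The method comes from Gridnev's proof \cite{gr} of the super Efimov effect \cite{nms}. There one meets a Birman--Schwinger operator whose norm diverges. In a suitable logarithmic variable its leading part reduces to the Volterra operator of integration on a long interval, whose singular values are explicit, and the remainder is shown not to affect the asymptotics. The same reduction applies to the exchange interaction between an electron and a hole with total momentum near $2k_F$. The main difference lies in the remainder. For small total momentum it cannot be controlled by a spectral estimate alone, and we use the Pauli principle instead.

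Several other ideas are borrowed. As in \cite{ghl}, we start from quadratic lower bounds on the kinetic energy \cite{bbhs} and on the relative entropy \cite{hls}. The scale $\Theta$ of a single wave underlies the calculation in \cite{dbbh}, and its analogue in dense quark matter was derived by physical arguments in \cite{dgr,ss}. Superpositions of several waves were already considered by Overhauser.

We write $C,c$ for positive constants that depend only on $d$ and may change from line to line. For a $2\times2$ matrix, $\tr$ is the trace and $|\cdot|$ is the Hilbert--Schmidt norm. The indicator function of a set $G$ is $1_G$, and $\ln_+=\max\{\ln,0\}$. Whenever a small parameter $t>0$ is present, $L:=\ln(1/t)$.

\section{Main Results}\label{sec:2}

We consider electrons of spin $1/2$ in $\R^d$, $d=2,3$, with the pair potential $1/|x|$. Lengths are measured in units of $1/k_F$, and energies and temperatures in units of $k_F^2$. The Coulomb coupling is then $\alpha=1/k_F$, and $\Theta=\exp(-\pi^{3/2}\alpha^{-1/2})$. A function $g(k)$ is identified with the operator $g(-i\nabla)$. The Fermi sea is the projection $P=1_{\{|k|<1\}}$.

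A bounded operator $B$ on $L^2(\R^d;\mathbb C^2)$ is \emph{periodic} if it commutes with the translations of some lattice. Let $\Gamma$ be the dual lattice. Then $B$ is a direct integral of its Bloch fibres, which act on the spaces $\ell^2(\eta+\Gamma;\mathbb C^2)$. For $q\in\Gamma$ and $k\in\R^d$ let $B_q(k)$ be the $2\times2$ block that takes the momentum $k-q/2$ to $k+q/2$. Clearly $|B_q(k)|^2\le2\|B\|^2$. We put $\Tr B=\int\tr B_0(k)\,dk$, which is $(2\pi)^d$ times the trace per unit volume, and $\|B\|_2^2=\Tr B^*B$. For self-adjoint $B$, for $g\ge0$ and for either sign,
\begin{equation}\label{2}
\Tr(gB^2)=\sum_{q\in\Gamma}\int g(k\pm q/2)\,|B_q(k)|^2\,dk .
\end{equation}

Let $v(p)=(2\pi|p|)^{-1}$ for $d=2$ and $v(p)=(2\pi^2|p|^2)^{-1}$ for $d=3$, so that $\int v(p)e^{ip\cdot x}dp=1/|x|$. Define the nonnegative quadratic forms
\begin{equation}
\V[f]=\iint v(k-k')\tr\bigl(f(k)^*f(k')\bigr)\,dk\,dk',\qquad X(B)=\sum_{q\in\Gamma}\V[B_q].
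\end{equation}
For scalar $f$ the trace is omitted. A \emph{state} is a periodic operator $0\le\gamma\le1$ with $\Tr(1+k^2)\gamma<\infty$. It is \emph{admissible} if $\Tr\gamma=\Tr P$. Its Hartree--Fock energy \cite{cll} and free energy are
\begin{gather}
\E(\gamma)=\frac12\Tr(k^2\gamma)+\alpha\mathcal D(\gamma)-\frac\alpha2X(\gamma),\qquad
\mathcal D(\gamma)=\frac12\sum_{q\ne0}v(q)\Bigl|\int\tr\gamma_q(k)\,dk\Bigr|^2,\\
\F_T(\gamma)=\E(\gamma)-T\Tr s(\gamma),\qquad s(\lambda)=-\lambda\ln\lambda-(1-\lambda)\ln(1-\lambda).
\end{gather}
In atomic units the energy per electron is $k_F^2\,\E(\gamma)/\Tr P$. The lattice is arbitrary, and no constant below depends on it. The \emph{number of waves} $M(\gamma)$ is the number of pairs $\pm q$ with $0<|q|\le3$ and $\gamma_q\ne0$.

\begin{theorem}\label{th:1}
For all sufficiently small $\alpha$ and all $M\in\{1,2,\dots,\infty\}$,
\begin{equation}\label{6}
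c\,\Theta^2\min\bigl\{1,M\Theta^{\frac{d-1}2}\bigr\}\le\E(P)-\inf_{M(\gamma)\le M}\E(\gamma)\le C\,\Theta^2\min\bigl\{1,M\Theta^{\frac{d-1}2}\bigr\},
\end{equation}
where the infimum is taken over admissible states.
\end{theorem}

\begin{theorem}\label{th:2}
For all sufficiently small $\alpha$ the following holds.

(a) If $0\le T\le c\Theta$, there is an admissible state whose free energy lies at least $c\Theta^2$ below that of every translation-invariant admissible state.

(b) If $T\ge C\Theta$, then $\F_T$ has a unique minimizer among all admissible states. It is translation invariant and a multiple of the identity in spin space.
\end{theorem}

\begin{remark}
The case $M=\infty$ and Theorem~\ref{th:2} are the precise meaning of (\ref{1}). By (\ref{6}), a state that attains half of the optimal gain has at least $c\,\Theta^{-(d-1)/2}$ waves. We do not determine the constant prefactors in (\ref{1}), nor the nature of the transition between $c\Theta$ and $C\Theta$.
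\end{remark}

We begin with two elementary tools. The first is the Schur test: for a symmetric kernel $K\ge0$, a weight $E>0$ and a set $G$,
\begin{equation}\label{schur}
\iint_{G\times G}K(k,k')|f(k)||f(k')|\,dk\,dk'\le\Bigl(\sup_k\int_G\frac{K(k,k')}{E(k')}\,dk'\Bigr)\int_GE|f|^2\,dk .
\end{equation}
With $K=v(k-k')$ and $E=1+|k+q/2|^2$ it gives
\begin{equation}\label{kato}
X(B)\le C\Tr\bigl((1+k^2)B^2\bigr)\qquad(B=B^*).
\end{equation}
The second is a geometric bound. A sphere in $\R^m$ meets a ball $\mathbb B_r$ of radius $r$ in a set of area at most $Cr^{m-1}$. Hence, for $m\le3$ and wherever $\mathbb B_r$ is centred,
\begin{equation}\label{geo}
\bigl|\{p\in\R^m:\ \bigl||p|-a\bigr|\le b\}\cap\mathbb B_r\bigr|\le Cb\,r^{m-1}.
\end{equation}
Put $\epsilon(k)=(k^2-1)/2$.

\begin{lemma}\label{lem:1}
Let $w(E)=\sup_k\int_{|\epsilon(k')|\le E}v(k-k')\,dk'$. Then $w(E)\le CE\ln(e/E)$ for $E\le1$, and $w(E)\le C\sqrt E$ for $E\ge1$. For small $t$,
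\begin{equation}\label{shell}
\sup_k\int_{|\epsilon(k')|\le tL}\frac{v(k-k')\,dk'}{\max\{|\epsilon(k')|,t\}}\le CL\ln L,\qquad
\sup_k\int_{\R^d}\frac{v(k-k')\,dk'}{\max\{|\epsilon(k')|,t\}}\le CL^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $E\le1$. The set $\{|\epsilon|\le E\}$ lies in $\{||k'|-1|\le2E\}$. By (\ref{geo}), the region $r/2<|k-k'|\le r$ contributes at most $C\min\{r,E\}$ to $w(E)$. We sum this over dyadic $r\le1$. The region $|k-k'|>1$ contributes at most $CE$. For $E\ge1$ the set lies in a ball of radius $\sqrt{3E}$, which gives the second bound. Each integral in (\ref{shell}) is at most $C\sum_jw(2^jt)/(2^jt)$. The sum has $O(\ln L)$ terms in the first case and runs over all $j\ge0$ in the second.
\end{proof}

Let $n(k)$ be a scalar admissible state, let $\gamma$ be any admissible state, and put $Q=\gamma-n$. Expanding the quadratic form $X$ gives, for any $\mu\in\R$,
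\begin{equation}\label{exp}
\E(\gamma)-\E(n)=\Tr(hQ)+\alpha\mathcal D(\gamma)-\frac\alpha2X(Q),\qquad h=\frac{k^2}2-\alpha\,v*n-\mu .
\end{equation}
If $n$ is radial and nonincreasing, then so is $v*n$. For $n=P$ we choose $\mu$ so that $h$ vanishes on the unit sphere. Then $h\epsilon\ge\epsilon^2$, that is, $h$ has the sign of $\epsilon$ and $|h|\ge|\epsilon|$.

The energy of an electron--hole pair with total momentum $q$ is
\begin{equation}\label{Eq}
E_q(k)=|\epsilon(k+q/2)|+|\epsilon(k-q/2)|=\max\bigl\{|k\cdot q|,\,|k^2-\sigma_q|\bigr\},\qquad\sigma_q:=1-q^2/4 .
\end{equation}
Let $E_{q,t}=\max\{E_q,t\}$. The Birman--Schwinger operator $\mathcal A_q(t)$ on $L^2(\R^d)$ has the kernel
\begin{equation}
E_{q,t}(k)^{-1/2}\,v(k-k')\,E_{q,t}(k')^{-1/2}.
\end{equation}
Thus $\V[f]\le\|\mathcal A_q(t)\|\int E_{q,t}|f|^2$, also for matrix-valued $f$. The leading term comes from $|q|\approx2$. We write $k=(z,p)\in\R\times\R^{d-1}$, with the $z$ axis along $q$.

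\begin{theorem}\label{th:3}
(i) For each $A>0$ there is $C_A$ such that, for all sufficiently small $t$ and all $q$ with $\sigma_q\le A/L$,
\begin{equation}
\|\mathcal A_q(t)\|\le L^2/\pi^3+C_AL .
\end{equation}

(ii) Let $\xi\ge1$ and $\delta=e^{-\xi}$. Let $G=\{\delta^2\le|z|\le\delta,\ |p|\le\delta\}$, and let $U$ be the measure of $\{|p|\le\delta\}\subset\R^{d-1}$. There is a function $0\le b\le1/2$, supported in $G$, such that
\begin{equation}\label{trial}
\int2|z|b^2\,dk=\frac{U\delta^4\xi}2,\qquad\int2|z|b^4\,dk\le\frac{U\delta^4}8,\qquad
\V[b]\ge\Bigl(\frac{4\xi^2}{\pi^3}-C\xi\Bigr)\frac{U\delta^4\xi}2 .
\end{equation}
\end{theorem}

To state the bounds on the remainder we recall the relative entropy. Let $t>0$, let $h$ be a real function with $h-\epsilon$ bounded, and let $n=(1+e^{h/t})^{-1}$. Given a state $\gamma$, let $m_k$ be the sum of the spectral measures of its Bloch fibre in the two basis vectors of momentum $k$. Put $dm=dm_k(\lambda)\,dk$. These basis vectors are eigenvectors of $n$. Hence, for $g\ge0$ and bounded $F\ge0$,
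\begin{equation}\label{klein}
\Tr\bigl(gF(\gamma)\bigr)=\int g(k)F(\lambda)\,dm,\qquad
\Tr\bigl(g\,(F(\gamma)-n)^2\bigr)=\int g(k)\bigl(F(\lambda)-n(k)\bigr)^2dm .
\end{equation}
With $Q=\gamma-n$, the relative entropy is
\begin{equation}\label{rel}
\Hrel=\int\phi(\lambda,n(k))\,dm=t^{-1}\Tr(hQ)-\Tr\bigl(s(\gamma)-s(n)\bigr),
\end{equation}
where $\phi(\lambda,\nu)=\lambda\ln\frac\lambda\nu+(1-\lambda)\ln\frac{1-\lambda}{1-\nu}$. The function $-s(\lambda)$ is a convex function of $(1-2\lambda)^2$. Comparing it with its tangent in that variable gives the known inequality $\phi(\lambda,\nu)\ge\frac{\ln((1-\nu)/\nu)}{1-2\nu}(\lambda-\nu)^2$. Therefore, as in \cite{hls},
\begin{equation}\label{hls}
t\Hrel\ge\Tr\Bigl(\frac{h}{\tanh(h/2t)}\,Q^2\Bigr)\ge\Tr\bigl(\max\{|h|,2t\}\,Q^2\bigr).
\end{equation}
Finally, let $\Omega_q=\{k:|k^2-\sigma_q|<|k\cdot q|\}$. This is the set where $\epsilon(k+q/2)$ and $\epsilon(k-q/2)$ have opposite signs.

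\begin{theorem}\label{th:4}
There is a constant $C_0$ such that the following holds for all small $t$.

(i) If $\sigma_q>0$, then $\V[1_{\Omega_q}f]\le C_0L\,\sigma_q^{-1}\int E_{q,t}|f|^2\,dk$.

(ii) Every state $B$ satisfies $X(B)\le C_0L\Tr\bigl(\max\{|\epsilon|,t\}B\bigr)$.

(iii) Let $h,n,\gamma,Q$ be as in (\ref{rel}), with $h\epsilon\ge\epsilon^2$. Let $\Pi_\pm=1_{\{\pm\epsilon>tL\}}$. Then $X(\Pi_\pm Q\Pi_\pm)\le C_0L\,t\Hrel$.
\end{theorem}

Theorem~\ref{th:3} is proved in Sec.~\ref{sec:3} and Theorem~\ref{th:4} in Sec.~\ref{sec:4}. We now deduce the main results from them. Fix $A=9\pi^3C_0$. We call $q$ \emph{critical} if $\sigma_q\le A/L$, and put $\Lambda=L^2/\pi^3+C_AL$. We shall use twice the following consequence of the definition of $\Theta$. For every $C_1>0$ there is $C_2$ such that
\begin{equation}\label{thr}
\alpha\bigl(L^2/\pi^3+C_1L\bigr)<1\qquad\text{whenever }C_2\Theta\le t<1 .
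\end{equation}
Indeed, the left side is less than $\alpha\pi^{-3}(L+\pi^3C_1/2)^2$, so one can take $C_2=e^{\pi^3C_1/2}$.

\begin{proof}[Proof of Theorem~\ref{th:1}]
\emph{Step 1: the left inequality.} Let $\xi_0=\frac12\ln(1/\Theta)$, so that $4\alpha\xi_0^2=\pi^3$. Put $\xi=\xi_0+K$ and $\delta=e^{-\xi}$, where $K\in[1,\xi_0]$ is a constant to be fixed. Choose $N=\min\{M,\lceil c\delta^{1-d}\rceil\}$ unit vectors $\omega_j$ such that the $2N$ points $\pm\omega_j$ have mutual distances at least $4\delta$. Rational points are dense in the sphere, so we may take the $\omega_j$ rational. Then all $2\omega_j$ lie in one lattice $\Gamma$.

Let $G_j,b_j$ be the set and the function of Theorem~\ref{th:3}(ii), with the $z$ axis along $\omega_j$. The $2N$ sets $G_j\pm\omega_j$ are disjoint. On $G_j$ we have $k^2<2|z|$. Hence exactly one of the momenta $k\pm\omega_j$ lies outside the Fermi sphere, and $E_{2\omega_j}(k)=2|z|$. On each such pair of momenta, with the outer one listed first, we replace $P$ by the projection
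\begin{equation}
\begin{pmatrix}u&b_j\tau\\ b_j\tau&1-u\end{pmatrix},\qquad u(1-u)=b_j^2,\quad u\le\tfrac12,\quad\tau=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation}
Here $\tau$ acts on spin, and $u\le b_j^2+4b_j^4$. The result is an admissible projection $\gamma$ with $M(\gamma)=N$. Since $\tr\tau=0$, we have $\mathcal D(\gamma)=0$. Keeping only the terms $q=\pm2\omega_j$ gives $X(\gamma-P)\ge4N\V[b]$.

Let $k\in G_j$ and $k'=k\pm\omega_j$. The distance from $k'$ to the unit sphere is at most $2|\epsilon(k')|\le4|z|$. If a unit ball is shifted by at most $4|z|$, it changes only within the shell $\{|\epsilon|\le8|z|\}$. Hence $|h(k')-\epsilon(k')|\le\alpha w(8|z|)\le C\alpha\xi|z|$ by Lemma~\ref{lem:1}. Now (\ref{exp}) and (\ref{trial}) give
\begin{align}
\E(\gamma)-\E(P)&\le2N\Bigl[(1+C\alpha\xi)\int2|z|(b^2+4b^4)\,dk-\alpha\V[b]\Bigr]\nonumber\\
&\le NU\delta^4\xi\Bigl[(1+C\alpha\xi)\Bigl(1+\frac1\xi\Bigr)-\frac{\xi^2}{\xi_0^2}+C\alpha\xi\Bigr].
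\end{align}
Since $\alpha\xi\le C/\xi_0$, the last bracket is at most $(C-2K)/\xi_0$, with $C$ independent of $K$. Fix $K$ so that $C-2K\le-1$. For small $\alpha$ we get $\E(\gamma)-\E(P)\le-NU\delta^4$. This is the left inequality in (\ref{6}), because $U\asymp\delta^{d-1}$ and $\delta^2=e^{-2K}\Theta$.

\emph{Step 2: the right inequality.} Let $\gamma$ be admissible with $M(\gamma)\le M$, and let $Q=\gamma-P$. Put
\begin{equation}
Q^+=(1-P)\gamma(1-P),\qquad Q^-=P(1-\gamma)P,\qquad\K=\Tr\bigl(|\epsilon|(Q^++Q^-)\bigr).
\end{equation}
Both $Q^\pm$ are states. From $h\epsilon\ge\epsilon^2$ we get $\Tr(hQ)\ge\K$, so that
\begin{equation}\label{low}
\E(\gamma)-\E(P)\ge\K-\frac\alpha2X(Q).
\end{equation}
The inequality $\gamma^2\le\gamma$ is the same as $Q^2\le Q^++Q^-$, see \cite{bbhs}. With (\ref{2}) it gives
\begin{equation}\label{bach}
\frac12\sum_q\int E_q|Q_q|^2\,dk\le\K .
\end{equation}
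For any small $t$, Theorem~\ref{th:4}(ii) and $\Tr1_{\{|\epsilon|<t\}}\le Ct$ give
\begin{equation}\label{diag}
X(Q^+)+X(Q^-)\le C_0L\,(\K+Ct^2).
\end{equation}

For critical $q$ we use Theorem~\ref{th:3}(i) and $E_{q,t}\le E_q+t1_{\{E_q<t\}}$. For the other $q$ we write $Q_q=1_{\Omega_q}Q_q+Q_q^+-Q_q^-$ and apply Theorem~\ref{th:4}(i) with $t^3$ in place of $t$. By the choice of $A$,
\begin{equation}
\V[Q_q]\le\frac{L^2}{\pi^3}\int(E_q+t^3)|Q_q|^2\,dk+3\V[Q_q^+]+3\V[Q_q^-].
\end{equation}
We sum over $q$ and use (\ref{bach}), the bound $\Tr Q^2\le C$, and (\ref{diag}) with $t^3$ in place of $t$. The result is
\begin{equation}\label{sum}
\frac12X(Q)\le(\Lambda+CL)\bigl(\K+tZ+Ct^3\bigr),\qquad Z=\sum_{q\ \mathrm{critical}}\int_{E_q<t}|Q_q|^2\,dk .
\end{equation}

There are two bounds on $Z$. First, $Z\le\Tr(1_{\{|\epsilon|<t\}}Q^2)\le Ct$, because $Q^2\le1$. Second, by (\ref{Eq}) the set $\{E_q<t\}$ is empty for $|q|>3$. For critical $q$ its measure is at most $Ct^{(d+1)/2}$, since $|z|<t/|q|\le t$ and, for fixed $z$, $|p|^2$ lies in an interval of length $2t$. As $|Q_q|^2\le2$, we get $Z\le CMt^{(d+1)/2}$. Altogether
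\begin{equation}
tZ+Ct^3\le Ct^2\min\{1,Mt^{(d-1)/2}\}.
\end{equation}
By (\ref{thr}) we can choose $t=C_2\Theta$ so that $\alpha(\Lambda+CL)<1$. Then (\ref{low}) and (\ref{sum}) give the right inequality in (\ref{6}).
\end{proof}

For positive temperature we need a self-consistent uniform state. Such states are studied in \cite{gl}; the following lemma is all that we use.

\begin{lemma}\label{lem:2}
For every $T>0$ there is a radial nonincreasing admissible state $n(k)$ such that $n=(1+e^{h/T})^{-1}$, with $h$ as in (\ref{exp}). There is also $k_*\ge0$ with $k_*^d\le2$ such that $h$ has the sign of $k^2-k_*^2$ and $|h|\ge|k^2-k_*^2|/2$. If $T\le1$, then $|k_*-1|\le CT$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the closed convex set of radial nonincreasing continuous functions that vanish at infinity, with the supremum norm. For $\Sigma\in\mathcal C$ there is a unique $\mu$ for which $n_\Sigma=(1+e^{(k^2/2-\alpha\Sigma-\mu)/T})^{-1}$ is admissible, and $\mu$ is Lipschitz in $\Sigma$. Hence $\Sigma\mapsto v*n_\Sigma$ maps $\mathcal C$ continuously into itself. The functions $n_\Sigma$ have a fixed integral and obey $n_\Sigma\le\min\{1,|k|^{-d}\}$, while $v\in L^1+L^3$. So the functions $v*n_\Sigma$ are uniformly bounded, equicontinuous and uniformly small at infinity. Schauder's theorem gives a fixed point.

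Let $k_*$ be the radius at which $h$ vanishes, or $k_*=0$ if $h>0$ everywhere. The statements about $h$ hold because $h-k^2/2$ is radial and nondecreasing. Since $n\ge1/2$ for $|k|<k_*$, we have $k_*^d\le2$. For $T\le1$,
\begin{equation*}
c\,|1-k_*^d|\le\int\bigl|n-1_{\{|k|<k_*\}}\bigr|\,dk\le\int e^{-|k^2-k_*^2|/2T}dk\le CT .\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
(a) Let $t=c_1\Theta$, where $c_1$ is a small constant, and let $\gamma$ be admissible and translation invariant. Then $\gamma-P=Q^+-Q^-$. Also $\alpha L\to0$ as $\alpha\to0$. So (\ref{low}) and (\ref{diag}) give $\E(\gamma)-\E(P)\ge\K/2-Ct^2$. For $\lambda\in[0,1]$ we have
\begin{equation*}
\tfrac12|\epsilon|\lambda-ts(\lambda)\ge-t\ln\bigl(1+e^{-|\epsilon|/2t}\bigr).
\end{equation*}
We apply this to the eigenvalues of $Q_0^+(k)+Q_0^-(k)$, use $s(\lambda)=s(1-\lambda)$, and integrate over $k$. For $T\le t$ we obtain
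\begin{equation}
\F_T(\gamma)\ge\F_t(\gamma)\ge\E(P)-Cc_1^2\Theta^2 ,
\end{equation}
with $C$ independent of $c_1$. On the other hand, the projection built in Step 1 above with $M=\infty$ has free energy at most $\E(P)-c\Theta^2$. It remains to take $c_1$ small.

(b) Take $n,h,k_*$ from Lemma~\ref{lem:2}. Let $\gamma$ be admissible and $Q=\gamma-n$. By (\ref{exp}) and (\ref{rel}) with $t=T$,
\begin{equation}
\F_T(\gamma)-\F_T(n)\ge T\Hrel-\frac\alpha2X(Q).
\end{equation}
By (\ref{hls}), $\Hrel>0$ unless $\gamma=n$. It therefore suffices to prove $\frac\alpha2X(Q)\le\theta\,T\Hrel$ for some $\theta<1$.

If $T\ge\sqrt\alpha$, then $\max\{|h|,2T\}\ge c\sqrt\alpha\,(1+k^2)$, because $k_*^2\le2$. Then (\ref{kato}) and (\ref{hls}) give $\alpha X(Q)\le C\sqrt\alpha\,T\Hrel$, which is enough.

For smaller $T$ we claim that, under the assumptions of Theorem~\ref{th:4}(iii),
\begin{equation}\label{key}
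\frac12X(Q)\le\bigl(L^2/\pi^3+CL\bigr)\,t\Hrel .
\end{equation}
By (\ref{2}) and (\ref{hls}), $\frac12\sum_q\int E_{q,t}|Q_q|^2\le t\Hrel$. For critical $q$ we use Theorem~\ref{th:3}(i). For the other $q$ let $S_q$ be the set where at least one of the numbers $|\epsilon(k\pm q/2)|$ is at most $tL$. Then
\begin{equation}
Q_q=1_{\Omega_q}Q_q+1_{S_q\setminus\Omega_q}Q_q+(\Pi_+Q\Pi_+)_q+(\Pi_-Q\Pi_-)_q .
\end{equation}
We estimate the first term by Theorem~\ref{th:4}(i), and the second by (\ref{schur}) and the first bound in (\ref{shell}). This gives
\begin{equation}
\V[Q_q]\le\Bigl(\frac{4L^2}{9\pi^3}+CL\ln L\Bigr)\int E_{q,t}|Q_q|^2\,dk+4\sum_\pm\V\bigl[(\Pi_\pm Q\Pi_\pm)_q\bigr].
\end{equation}
For small $t$ the bracket is less than $\Lambda$. Summing over $q$ and using Theorem~\ref{th:4}(iii) proves (\ref{key}).

Now let $T\le\sqrt\alpha$ and measure momenta in units of $k_*$. The function $k_*^{-2}h(k_*k)$ satisfies the assumptions of Theorem~\ref{th:4}(iii), with $t=T/k_*^2$. In the new units $X$ is divided by $k_*^{d+1}$ and $T\Hrel$ by $k_*^{d+2}$. So (\ref{key}) holds in the original units with an extra factor $k_*^{-1}$. Since $|k_*-1|\le CT$, this factor and the difference between $t$ and $T$ only change the constant $C$. Thus (\ref{key}) holds with $t=T$. By (\ref{thr}) the required $\theta<1$ exists for $T\ge C_2\Theta$.
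\end{proof}

\section{Norm of the leading term}\label{sec:3}

Let $J$ be the Volterra operator on $L^2(0,\ell)$, $(J\varphi)(y)=\int_0^y\varphi(y')\,dy'$. The kernel of $JJ^*$ is $\min\{y,y'\}$. The equation $JJ^*\varphi=\lambda\varphi$ is equivalent to $-\lambda\varphi''=\varphi$ with $\varphi(0)=\varphi'(\ell)=0$. Hence the singular values of $J$ are $\ell/(\pi(j-\frac12))$, $j\ge1$, as in \cite{gr}. In particular,
\begin{equation}\label{volt}
\|J\|=\frac{2\ell}\pi,\qquad JJ^*\varphi=\frac{4\ell^2}{\pi^2}\varphi\quad\text{for}\quad\varphi(y)=\sin\frac{\pi y}{2\ell}.
\end{equation}
We first treat a one-dimensional problem.

\begin{lemma}\label{lem:3}
Let $\kappa(z)=\pi^{-1}\ln_+(1/|z|)+C_1(1+|z|)^{-1/2}$, with $C_1$ fixed. Let $\delta>0$, $\ell=\ln_+(1/\delta)$ and $E(z)=\max\{2|z|,\delta\}$. There is $C$, depending only on $C_1$, such that for all $f\ge0$
\begin{equation}
\iint\kappa(z-z')f(z)f(z')\,dz\,dz'\le\Bigl(\frac{4\ell^2}{\pi^3}+C(\ell+1)\Bigr)\int Ef^2\,dz .
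\end{equation}
\end{lemma}

\begin{proof}
Put $\rho=\max\{|z|,|z'|,\delta\}$. Using $\ln_+(ab)\le\ln_+a+\ln_+b$ we get
\begin{equation}\label{split}
\kappa(z-z')\le\frac1\pi\ln_+\frac1\rho+1_{\{|z-z'|<\rho/2\}}\ln\frac\rho{|z-z'|}+C(1+|z-z'|)^{-1/2}.
\end{equation}
We apply (\ref{schur}) to the last two terms. Let $\rho_0=\max\{|z|,\delta\}$. If $|z-z'|<\rho/2$, then $\rho\le2\rho_0$ and $E(z')\ge\rho_0$. So the Schur integral of the second term is at most
\begin{equation*}
\frac1{\rho_0}\int_{|\zeta|<\rho_0}\ln\frac{2\rho_0}{|\zeta|}\,d\zeta\le C .
\end{equation*}
For the third term, the region $|z'|\le1$ contributes at most $C(\ell+1)$. The region $|z'|>1$ contributes at most $C$, by H\"older's inequality with exponents $3$ and $3/2$.

The first term in (\ref{split}) vanishes if $\delta\ge1$. Otherwise put $F(y)=\int_{|z|<\delta e^y}f\,dz$ for $0\le y\le\ell$. Then
\begin{equation}
\iint\ln_+\frac1\rho\;f(z)f(z')\,dz\,dz'=\int_0^\ell F(y)^2dy .
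\end{equation}
With $z=\delta e^y$ we have $F'(y)=z(f(z)+f(-z))$. The Cauchy--Schwarz inequality gives
\begin{equation}
F(0)^2\le2\int_{|z|<\delta}Ef^2\,dz,\qquad\int_0^\ell F'(y)^2dy\le\int_{\delta<|z|<1}Ef^2\,dz .
\end{equation}
Since $F=F(0)+JF'$, we have $\|F\|\le\sqrt\ell\,F(0)+(2\ell/\pi)\|F'\|$ by (\ref{volt}). Hence $\|F\|^2\le(4\ell^2/\pi^2+2\ell)\int Ef^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}]
(i) It suffices to bound $\V[f]$ for scalar $f\ge0$. We first remove the dependence on $q$. Fix $z$. By (\ref{Eq}), the set $\{p:E_{q,t}(z,p)<a\}$ is empty if $a\le\max\{|q||z|,t\}$. In any case $|p|^2$ lies on it in an interval of length $2a$. As $d-1\le2$, its measure is at most that of the ball $\{|p|^2<2a\}$.

Let $f^*$ be the symmetric decreasing rearrangement of $f$ in the variable $p$. The layer cake formula and the preceding observation give
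\begin{equation}\label{rearr}
\int E_{q,t}f^2\,dk\ge\int\max\{|q||z|,\tfrac12|p|^2,t\}\,(f^*)^2\,dk .
\end{equation}
The Riesz rearrangement inequality \cite[Theorem 3.7]{ll} states that $\iint f_1(p)f_2(p-p')f_3(p')\,dp\,dp'$ does not decrease when the nonnegative functions $f_i$ are replaced by $f_i^*$. Applied for fixed $z,z'$, it gives $\V[f]\le\V[f^*]$.

For $\sigma_q\le A/L<1$ we have $|q|\ge2(1-A/L)$. Put $D(p)=\max\{|p|,\sqrt t\}$. The weight on the right of (\ref{rearr}) is then at least $(1-A/L)\max\{2|z|,D^2/2\}$. So it is enough to prove, for $f\ge0$,
\begin{equation}\label{model}
\V[f]\le\bigl(L^2/\pi^3+CL\bigr)\int\max\{2|z|,\tfrac12D(p)^2\}\,f^2\,dk .
\end{equation}

For $u\in\R^{d-1}\setminus\{0\}$ the function $z\mapsto v(z,u)$ is a positive superposition of Gaussians. It therefore defines a nonnegative form $\langle\cdot,\cdot\rangle_u$ on functions of $z$. With $f_p=f(\cdot,p)$,
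\begin{equation}
2\langle f_p,f_{p'}\rangle_{p-p'}\le\Bigl(\frac{D(p)}{D(p')}\Bigr)^{1/2}\langle f_p,f_p\rangle_{p-p'}+\Bigl(\frac{D(p')}{D(p)}\Bigr)^{1/2}\langle f_{p'},f_{p'}\rangle_{p-p'}.
\end{equation}
Integrating over $p$ and $p'$ we obtain
\begin{equation}\label{fib}
\V[f]\le\int dp\iint\kappa_p(z-z')f_p(z)f_p(z')\,dz\,dz',\qquad
\kappa_p(z)=\int v(z,p'-p)\Bigl(\frac{D(p)}{D(p')}\Bigr)^{1/2}dp' .
\end{equation}

To estimate $\kappa_p$, write $D=D(p)$ and $u=p'-p$. A direct integration gives
\begin{equation}\label{disc}
\int_{|u|\le D}v(z,u)\,du=\begin{cases}\pi^{-1}\operatorname{arsinh}(D/|z|),&d=2,\\(2\pi)^{-1}\ln(1+D^2/z^2),&d=3.\end{cases}
\end{equation}
If $|u|\le D/2$, the last factor in (\ref{fib}) is at most $1+C|u|/D$. By (\ref{disc}) this region contributes at most $\pi^{-1}\ln_+(D/|z|)+C\min\{1,D/|z|\}$. If $|u|>D/2$, then $|p'|\le3|u|$, and this region contributes at most
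\begin{equation}
C\int_{\R^{d-1}}\frac{(D/|p'|)^{1/2}\,dp'}{(|z|+D+|p'|)^{d-1}}\le C\Bigl(\frac D{|z|+D}\Bigr)^{1/2}.
\end{equation}
Thus $\kappa_p(z)\le\kappa(z/D)$, with $\kappa$ as in Lemma~\ref{lem:3} and $C_1$ independent of $p$ and $t$. For each $p$ we substitute $z\to Dz$ and apply that lemma with $\delta=D/2$. Since $D\ge\sqrt t$, we have $\ell\le L/2+\ln2$. This proves (\ref{model}).

(ii) On $G$ put $y=\ln(\delta/|z|)\in[0,\xi]$ and
\begin{equation}
b=\frac{\delta^2}{2|z|}\,\varphi(y),\qquad\varphi(y)=\sin\frac{\pi y}{2\xi}.
\end{equation}
Then $0\le b\le1/2$, and the first two relations in (\ref{trial}) follow by integration.

The ball $\{|p|\le\delta\}$ overlaps its translate by $u$ in a set of measure at least $U(1-C|u|/\delta)$. Both expressions in (\ref{disc}) are at least $\pi^{-1}\ln(D/|z|)$. Using also $|z-z'|\le2\max\{|z|,|z'|\}$, we get
\begin{equation}
\iint_{|p|,|p'|\le\delta}v(z-z',p-p')\,dp\,dp'\ge U\Bigl(\frac1\pi\ln\frac\delta{|z-z'|}-C\Bigr)\ge U\Bigl(\frac1\pi\min\{y,y'\}-C\Bigr).
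\end{equation}
The measure $b\,dz$, summed over the two signs of $z$, equals $\delta^2\varphi(y)\,dy$. Hence
\begin{equation}
\V[b]\ge U\delta^4\bigl(\pi^{-1}(\varphi,JJ^*\varphi)-C\xi^2\bigr).
\end{equation}
The last relation in (\ref{trial}) follows from (\ref{volt}) with $\ell=\xi$ and $\|\varphi\|^2=\xi/2$.
\end{proof}

\section{Bounds for the remainder}\label{sec:4}

The curvature of the Fermi surface shortened the interval in Sec.~\ref{sec:3} from $L$ to $L/2$. At $q=0$ the two Fermi spheres in (\ref{Eq}) coincide and there is no such shortening. So the norm of $\mathcal A_q(t)$ is not useful for small $q$. Instead we estimate separately the block of $Q$ that crosses the Fermi surface and the two blocks that do not. The first lives on the thin set $\Omega_q$. The other two have a sign, or nearly so, by the Pauli principle.

\begin{proof}[Proof of Theorem~\ref{th:4}(i)]
The set $\Omega_0$ is empty, so let $0<|q|<2$ and write $\sigma=\sigma_q\in(0,1)$. Then $\Omega_q\subset\{|k|<2\}$. Consider the measure $d\varrho=1_{\Omega_q}E_{q,t}^{-1}\,dk$. We claim that for every ball $\mathbb B_r$
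\begin{equation}\label{growth}
\varrho(\mathbb B_r)\le Cr^{d-1}\min\{r/t,\,1/\sigma\}.
\end{equation}
The first bound is immediate from $E_{q,t}\ge t$. For the second we use $E_{q,t}\ge|q||z|$ and split $\Omega_q$ into two parts.

Let $|z|\le\sqrt\sigma/2$. Then $a^2:=\sigma-z^2\ge3\sigma/4$, and on $\Omega_q$ we have $||p|-a|<|q||z|/a$. By (\ref{geo}) with $m=d-1$, the slice of $\Omega_q\cap\mathbb B_r$ at height $z$ has measure at most $C|q||z|\,r^{d-2}/\sqrt\sigma$. We divide by $|q||z|$ and integrate over an interval of length $2r$. This part contributes at most $Cr^{d-1}/\sqrt\sigma$.

Let $|z|>\sqrt\sigma/2$. Then $E_{q,t}\ge|q|\sqrt\sigma/2$. On $\Omega_q$ we have $|k^2-\sigma|<2|q|$, and hence $||k|-\sqrt\sigma|<2|q|/\sqrt\sigma$. By (\ref{geo}) with $m=d$, this part contributes at most $Cr^{d-1}/\sigma$. This proves (\ref{growth}).

In particular $\varrho(\R^d)\le C/\sigma$. A dyadic decomposition in $|k-k'|$ now gives
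\begin{equation}
\int v(k-k')\,d\varrho(k')\le\frac C\sigma+C\sum_{j\ge0}\min\Bigl\{\frac{2^{-j}}t,\frac1\sigma\Bigr\}\le\frac{CL}\sigma .
\end{equation}
The statement follows from (\ref{schur}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:4}(ii)]
For $p\in\R^d$ let $B^{(p)}=e^{ip\cdot x}Be^{-ip\cdot x}$. This operator is periodic, satisfies $0\le B^{(p)}\le1$, and has the blocks $B_q(k-p)$. Hence
\begin{equation}\label{Xp}
X(B)=\int v(p)\Tr\bigl(BB^{(p)}\bigr)\,dp=\int v(p)\,\bigl\|B^{1/2}(B^{(p)})^{1/2}\bigr\|_2^2\,dp .
\end{equation}
The change in the order of integration is justified by (\ref{schur}), as in (\ref{kato}).

Let $\chi(k)$ be the indicator function of $\{|\epsilon(k-p)|\le|\epsilon(k)|\}$. We insert $1=\chi+(1-\chi)$ between the two square roots. In each of the two terms we bound one square root by its norm, which is at most $1$. This gives
\begin{equation}
\bigl\|B^{1/2}(B^{(p)})^{1/2}\bigr\|_2^2\le2\Tr(\chi B)+2\Tr\bigl((1-\chi)B^{(p)}\bigr).
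\end{equation}
After the shift $k\to k+p$ in the second trace, the right side is at most
\begin{equation}
2\int\Bigl(1_{\{|\epsilon(k-p)|\le|\epsilon(k)|\}}+1_{\{|\epsilon(k+p)|\le|\epsilon(k)|\}}\Bigr)\tr B_0(k)\,dk .
\end{equation}
Substituting into (\ref{Xp}) we obtain $X(B)\le4\Tr\bigl(w(|\epsilon|)B\bigr)$. By Lemma~\ref{lem:1}, $w(|\epsilon|)\le CL\max\{|\epsilon|,t\}$.
\end{proof}

At positive temperature $\Pi_+Q\Pi_+$ is no longer a positive operator. We write it as a positive operator plus a term that is very costly in entropy.

\begin{proof}[Proof of Theorem~\ref{th:4}(iii)]
Let $F(\lambda)=\lambda$ for $\lambda>1/L$ and $F(\lambda)=0$ otherwise. Then $\Pi_+Q\Pi_+=B+S$, where
\begin{equation}
B=\Pi_+F(\gamma)\Pi_+,\qquad S=\Pi_+\bigl(\gamma-F(\gamma)-n\bigr)\Pi_+ .
\end{equation}
The operator $B$ is a state. We apply part (ii) to $B$. To $S$ we apply (\ref{schur}), the second bound in (\ref{shell}), and (\ref{2}). Since $\epsilon>t$ on the range of $\Pi_+$, we get
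\begin{equation}\label{BS}
X(\Pi_+Q\Pi_+)\le2X(B)+2X(S)\le CL\Tr(\epsilon B)+CL^2\Tr(\epsilon S^2).
\end{equation}

Let $\epsilon(k)>tL$. Put $\beta=h(k)/t$ and $\nu=n(k)$, so that $\beta\ge L$ and $\nu\le e^{-\beta}$. We claim that for all $\lambda\in[0,1]$
\begin{equation}\label{scalar}
\beta F(\lambda)\le4\phi(\lambda,\nu),\qquad\beta\bigl(\lambda-F(\lambda)-\nu\bigr)^2\le\frac{16}L\,\phi(\lambda,\nu).
\end{equation}
We use the elementary inequalities
\begin{equation}
\phi(\lambda,\nu)\ge\lambda\ln\frac\lambda\nu-\lambda+\nu\ge\frac{(\lambda-\nu)^2}{2\max\{\lambda,\nu\}} .
\end{equation}
If $\lambda>\sqrt\nu$, then $\phi\ge\lambda(\beta/2-1)\ge\lambda\beta/4$, provided $L\ge4$. Both $\lambda-F(\lambda)$ and $\nu$ lie between $0$ and $\min\{\lambda,1/L\}$, so the square of their difference is at most $\lambda/L$. This gives (\ref{scalar}) in this case. If $\lambda\le\sqrt\nu$, then $\lambda\le e^{-L/2}\le1/L$, so $F(\lambda)=0$. Moreover,
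\begin{equation}
\phi\ge\tfrac12e^{\beta/2}(\lambda-\nu)^2\ge\tfrac1{16}\beta L(\lambda-\nu)^2,
\end{equation}
and (\ref{scalar}) holds again.

We integrate (\ref{scalar}) with respect to $m$ over $\{\epsilon(k)>tL\}$, where $\epsilon\le t\beta$. By (\ref{klein}),
\begin{equation}
\Tr(\epsilon B)\le4t\Hrel,\qquad\Tr(\epsilon S^2)\le\Tr\bigl(\epsilon\,\Pi_+(\gamma-F(\gamma)-n)^2\bigr)\le\frac{16}L\,t\Hrel .
\end{equation}
Together with (\ref{BS}) this proves the bound for $\Pi_+$.

For $\Pi_-$ we repeat the argument with $1-\gamma$, $1-n$, $-h$, $-\epsilon$ in place of $\gamma$, $n$, $h$, $\epsilon$. This leaves $\Hrel$ unchanged, because $\phi(1-\lambda,1-\nu)=\phi(\lambda,\nu)$. The operator $\Pi_-F(1-\gamma)\Pi_-$ is a state, since $\Pi_-$ is supported in the unit ball.
\end{proof}

\end{document}
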